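\documentclass[reqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ee}{\mathbf{e}}
\def\a{\alpha}
\def\l{\lambda}

\title{\textsc{\textbf{The sharp spectral dichotomy for quasiperiodic cocycles in compact Lie groups}}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
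Karaliolios proved that a smooth cocycle in $\T^d\times SU(2)$, close to a constant and over a Diophantine rotation $\a$, is either measurably reducible or weak mixing in the fibers. We show that this dichotomy holds near constants in the H\"older class $C^r$ if and only if
$\sum_{k\ne0}|k|^{-2r}\|k\cdot\a\|_\Z^{-2}<\infty$.
For $d=1$ we remove the closeness to constants: under the same condition, the dichotomy holds exactly for the cocycles of degree zero. We extend these results to every compact connected Lie group by determining the pure point subspace. Along the way we prove that smooth one-frequency cocycles of degree zero, homotopic to constants, are almost reducible over every irrational rotation.
\end{abstract}

\tableofcontents

\section{Introduction and statement of the results}

This article concerns the maps $(\a,A)\colon(x,y)\mapsto(x+\a,A(x)y)$ of $\T^d\times G$, where $G$ is a compact connected Lie group and the rotation by $\a$ is minimal. Their local theory goes back to Krikorian \cite{KrAst} and Eliasson \cite{El}. Our starting point is Theorem 1.1 of Karaliolios \cite{Ka18}. It assumes that $G=SU(2)$, that $\a$ is Diophantine, and that $A$ is $C^\infty$ and close to a constant. It states that either the cocycle is measurably reducible, or it has continuous spectrum, without being mixing, in the orthogonal complement of $L^2(\T^d)$.

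We determine the exact balance of arithmetics and regularity under which this is true. Let us say that a cocycle in $\T^d\times SU(2)$ \emph{satisfies the dichotomy} if
\begin{enumerate}
\item either it is measurably reducible, so that its spectrum is pure point,
\item or it is uniquely ergodic and rigid, with purely singular continuous spectrum in the orthogonal complement of $L^2(\T^d)$.
\end{enumerate}
For real $r>1$, let $C^r$ be the H\"older--Zygmund class, and put
\[
\Sigma_r(\a)=\sum_{k\in\Z^d\setminus\{0\}}\frac1{|k|^{2r}\,\|k\cdot\a\|_\Z^2},
\]
where $\|\cdot\|_\Z$ is the distance to $\Z$. When $d=1$, the \emph{degree} of the cocycle is $\lim\frac1n\|\partial A_n\|_\infty$, where $(\a,A)^n=(n\a,A_n)$.

\begin{thm}\label{main}
Let $\a\in\T^d$ be minimal, $r>1$ and $G=SU(2)$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\Sigma_r(\a)<\infty$.
\item[(b)] All cocycles over $\a$ in some $C^r$ neighborhood of the constants satisfy the dichotomy.
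\end{enumerate}
If $d=1$, they are also equivalent to:
\begin{enumerate}
\item[(c)] A $C^r$ cocycle over $\a$ satisfies the dichotomy iff its degree is zero.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
If $\a\in DC(\gamma,\tau)$, these statements hold for every $r>\tau$. In the $C^\infty$ category, (b) holds iff $\a$ is Diophantine, and so does (c) when $d=1$.
\end{cor}

Two remarks are in order. Firstly, the inequality $r>\tau$ is sharp, since $\Sigma_\tau(\a)=\infty$ as soon as $\liminf|k|^\tau\|k\cdot\a\|_\Z<\infty$. For almost every $\a$, condition (a) reads $r>d$. Secondly, the global results of \cite{Ka18} require a recurrent Diophantine rotation, and (c) dispenses with this hypothesis.

In \cite{Ka18} a similar picture is expected for semisimple groups. There the two behaviors can coexist, as one sees by embedding an ergodic $SU(2)$ cocycle in $SU(3)$. The next theorem says how they are distributed. Recall that there are a closed subgroup $H\subset G$, the \emph{Mackey group}, and a measurable $g\colon\T^d\to G$ such that the cocycle $g(\cdot+\a)^{-1}Ag$ takes values in $H$ and is ergodic on $\T^d\times H$ \cite{Zi}. We denote by $H^0$ the identity component of $H$.

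\begin{thm}\label{general}
Let $G$ be a compact connected Lie group and $r>1$. There is $\varepsilon_0=\varepsilon_0(G,d,r)>0$ with the following property. Let $\Sigma_r(\a)<\infty$, let $A\in C^r(\T^d,G)$, and suppose that
\begin{enumerate}
\item[(L)] $A=ce^{f}$ with $c\in G$ and $\|f\|_{C^r}<\varepsilon_0\Sigma_r(\a)^{-1/2}$, or
\item[(G)] $d=1$ and $(\a,A)$ has degree zero.
\end{enumerate}
Let $K=[H^0,H^0]$, which is connected and semisimple. Then:
\begin{enumerate}
\item $H/K$ is abelian, and the closed span of the eigenfunctions in $L^2(\T^d\times G)$ is the space of functions of $(x,Kg(x)^{-1}y)$.
\item The cocycle is rigid, and in the orthogonal complement of this space its spectrum is purely singular continuous.
\item If $A$ is homotopic to a constant, it is measurably reducible iff $K$ is trivial.
\end{enumerate}
\end{thm}

The global case rests on the following theorem, which has no arithmetic hypothesis.

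\begin{thm}\label{ar}
Let $\a\in\T$ be irrational, $r>1$, and let $A\in C^r(\T,G)$ have degree zero. Then $(\a,A)$ is rigid. If $A$ is homotopic to a constant, there exist $N_n\to\infty$, $c_n\in G$ and $B_n\in C^\infty(\T,G)$ such that, for all integers $0\le j<r$,
\[
\|\partial^jB_n\|_\infty\le CN_n^{j},\qquad
\big\|\partial^j\big(B_n(\cdot+\a)AB_n^{-1}-c_n\big)\big\|_\infty\le CN_n^{j-r}.
\]
In particular, a $C^\infty$ cocycle over $\a$ is $C^\infty$ almost reducible iff it has degree zero and is homotopic to a constant.
\end{thm}

Almost reducibility in degree zero was known for smooth cocycles over recurrent Diophantine rotations \cite{Kr01,Fr04,Ka16}, and for analytic cocycles over all irrational rotations by the work of Hou, Pan and Zhou \cite{HPZ}. The note \cite{Ka26} treats $SO(3)$ cocycles not homotopic to constants, under a recurrent condition, and announces further work on the smooth case. Singularity of the spectrum for circle extensions of degree zero is proved in \cite{GLL}. For the local theory in finite regularity in $SL(2,\R)$, see \cite{Ch,CLW}.

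The proofs have two parts. The first is a K.A.M. scheme whose error at frequency $N$ is $O(N^{-r})$, with no loss. It combines several known devices: the reduction of resonances of \cite{El,KrAst}, the exact elimination of non-resonant modes and the use of Floquet theory of Hou and You \cite{HY}, geometrically growing scales as in \cite{Po}, and the Moser--Zehnder smoothing method \cite{Ze}. The second part starts from a measurable invariant section of $G/H$. We approximate it by differentiable sections with square summable increments, which play the role of the square summable angles of \cite{Ka14,Ka18}. We then transport a frame along the approximations. The frames converge in $L^2$, and in the limit frame the cocycle is, modulo $K$, as regular as $A$. A linear cohomological equation finishes the proof.

Two cases are not settled here. For $d\ge2$, we do not know whether closeness to constants can be replaced by $\|\partial A_n\|_\infty=o(n)$. Some hypothesis is needed, because cocycles of non-zero degree can be pulled back to $\T^d$. For $d=1$, we consider non-zero degree only in $SU(2)$.

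\section{Notation and definitions}

We write $\ee(t)=e^{2i\pi t}$ and fix a lift of $\a$ to $\R^d$. The symbol $\lesssim$ means inequality up to a constant independent of the scales and of the step of the scheme.

\subsection{The group $G$}

We view $G$ as a subgroup of $U(m)$, with Lie algebra $\fg$, and use the operator norm on matrices. We need the following classical facts (see \cite{BtD} for the background).
\begin{enumerate}
\item[(G1)] If $S\subset G$ lies in a torus and $S'$ lies in a torus commuting with $S$, then $S\cup S'$ lies in a torus. Indeed, $S$ is central in the identity component of its centralizer, and so belongs to every maximal torus of that group.
\item[(G2)] $G$ has a finite cover which is the product of a torus and a simply connected group. In this cover the centralizer of each element is connected \cite{Bo}, so any two commuting elements lie in a torus.
\item[(G3)] Every closed subgroup of $G$ is the stabilizer of a vector in a finite dimensional unitary representation \cite{Mo}. The coefficients of such a representation are polynomials in the matrix entries and their conjugates.
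\end{enumerate}

Let $V$ be a finite dimensional unitary representation and $\TT$ a maximal torus, with Lie algebra $\ft$. The weights are the real linear forms $\mu$ on $\ft$ such that $e^Xv=\ee(\mu(X))v$ for some $v\neq0$ and all $X\in\ft$. There are finitely many of them, and maximal tori are conjugate. Hence there is a constant $D=D(V)\ge2$ such that, for every set $J$ of weights,
\begin{enumerate}
\item[(W)] the linear relations within $J$ are spanned by integer relations $\sum n_\mu\mu=0$ with $\sum|n_\mu|\le D$, and the map $X\mapsto(\mu(X))_{\mu\in J}$ has, on its image, a linear right inverse of norm at most $D$ for the maximum norm.
\end{enumerate}

\subsection{Functional spaces}

By $C^r$ we mean $B^r_{\infty,\infty}$. This is the usual H\"older space if $r\notin\Z$, and it contains the $r$ times continuously differentiable functions if $r\in\Z$. Fix an integer $s>r$. For a function of $x\in\R^d$, or of $(t,x)\in\R\times\R^d$, and $N\ge1$, let
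\[
|f|_N=\sum_{|\beta|\le s}\frac{\|\partial_x^\beta f\|_\infty}{\beta!\,N^{|\beta|}}.
\]
This norm is submultiplicative and decreases with $N$. If $B$ is $G$-valued and $N\le N'$, then
\begin{equation}\label{dilute}
|B^{-1}|_N=|B|_N,\qquad |B|_{N'}-1\le\frac N{N'}\,(|B|_N-1).
\end{equation}
For a fixed smooth map $\Theta$, the chain rule gives $|\Theta(f)-\Theta(f')|_N\lesssim|f-f'|_N$ as long as $|f|_N,|f'|_N\lesssim1$. We use this without further mention.

Let $\chi$ be a smooth even function, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. Let $S_N$ be the convolution in $x$ with Fourier multiplier $\chi(|k|/N)$. For $N\le M\le N'$ we have the standard estimates
\begin{gather}
|S_Nf|_N\lesssim\|f\|_\infty,\qquad \|f-S_Nf\|_\infty\lesssim N^{-1}\|\partial_x f\|_\infty,\label{S1}\\
|f-S_{N'}f|_{N'}\lesssim(M/N')^s|f|_M,\label{S2}\\
|S_{N'}f-S_Nf|_M\lesssim\big(N^{-r}+M^{-s}N'^{\,s-r}\big)\|f\|_{C^r}.\label{S3}
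\end{gather}
The two terms in \eqref{S3} bound the derivatives of order $0$ and $s$, and the others follow by interpolation. In $L^2(\T^d)$, the orthogonal projection on the frequencies $|k|\le N$ is denoted by $\Pi_N$.

\subsection{Arithmetics}

Let $\Psi(N)=\max_{0<|k|\le N}\|k\cdot\a\|_\Z^{-1}$. Thus $\a\in DC(\gamma,\tau)$ means that $\Psi(N)\le\gamma N^\tau$ for all $N\geq1$. Let also $m_j$ be the maximum of $\|k\cdot\a\|_\Z^{-1}$ over $2^j\le|k|<2^{j+1}$.

\begin{lem}\label{arith}
The conditions $\Sigma_r(\a)<\infty$, $(2^{-jr}m_j)\in\ell^2$ and $(2^{-jr}\Psi(2^j))\in\ell^2$ are equivalent. They imply that $r>d$.
\end{lem}

\begin{proof}
The first clearly implies the second. The second implies the third, because $\Psi(2^j)\le\sum_{i\le j}m_i$ and convolution with a summable sequence preserves $\ell^2$. To close the circle we use R\"ussmann's observation \cite{Ru}. The points $k\cdot\a$ with $|k|\le N$ are $\Psi(2N)^{-1}$-separated in $\T$, and one of them is $0$. Hence $\sum_{0<|k|\le N}\|k\cdot\a\|_\Z^{-2}\lesssim\Psi(2N)^2$, and we sum over dyadic shells. Finally, $\Psi(N)\gtrsim N^d$ by the pigeonhole principle.
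\end{proof}

\subsection{Cocycles in $\T^d\times G$}

The Koopman operator is $Uf=f\circ(\a,A)$, acting on $L^2$ of the Haar measure. The cocycle is \emph{measurably reducible} if $B(\cdot+\a)AB^{-1}$ is constant for some measurable $B\colon\T^d\to G$. It is $C^\infty$ \emph{almost reducible} if smooth conjugations bring it arbitrarily $C^\infty$-close to constants. It is \emph{rigid} if $(\a,A)^{n_j}\to\mathrm{Id}$ uniformly for some $n_j\to\infty$. By the Riemann--Lebesgue lemma, a rigid cocycle has singular spectrum.

The scheme is run on a suspension. Write $z=(t,x)\in\R\times\R^d$, and consider the dual lattices
\[
\Lambda=\{(n,p-n\a):n\in\Z,\ p\in\Z^d\},\qquad
\Lambda^*=\{(\omega,k):k\in\Z^d,\ \omega-k\cdot\a\in\Z\}.
\]
A \emph{twist} is a homomorphism $h\colon\Lambda\to G$ whose image lies in a torus. A map $w$ from $\R^{1+d}$ to a representation of $G$ is \emph{$h$-equivariant} if $w(z+\l)=h(\l)w(z)$. A \emph{system} is a twist $h$ together with a continuous $h$-equivariant $F\colon\R^{1+d}\to\fg$. Its fundamental solution is defined by $\partial_t\Phi=F\Phi$ and $\Phi(0,x)=1$.

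A \emph{conjugation} from $h$ to $h'$ is a map $B\colon\R^{1+d}\to G$ such that
\[
B(z+\l)=h'(\l)B(z)h(\l)^{-1},
\]
with $\partial_tB$ and $\partial_x^\beta B$, $|\beta|\le s$, continuous. It sends $(h,F)$ to $(h',B*F)$, where
\[
B*F=\partial_tB\,B^{-1}+\Ad(B)F.
\]
The new fundamental solution is $B(t,x)\Phi(t,x)B(0,x)^{-1}$. Hence the \emph{return map} $h(1,-\a)^{-1}\Phi(1,\cdot)$ gets conjugated, as a cocycle over $\a$, by $B(0,\cdot)$.

Suppose that $A=ce^{f_l}\cdots e^{f_1}$ with $f_j\in C^r(\T^d,\fg)$. In case (L) we take $l=1$. If $A$ is homotopic to a constant, we obtain such a product with $c=1$ by subdividing and smoothing a homotopy. Let $\vartheta_1,\dots,\vartheta_l$ be bump functions of integral $1$, with consecutive disjoint supports in $(0,1)$. Put
\[
h_*(n,p-n\a)=c^{-n},\qquad F_*(t,x)=\sum_j\vartheta_j(t)f_j(x)\quad(0\le t\le1),
\]
and extend $F_*$ by equivariance. The return map of $(h_*,F_*)$ is $A$. We set
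\[
a=\sup_t\|F_*(t,\cdot)\|_{C^r},\qquad F_N=S_NF_*.
\]
Convolutions preserve equivariance, so each $(h_*,F_N)$ is a system.

\section{The K.A.M. scheme}

\subsection{Resonances}

Let $Q(T,N)=\{(\omega,k)\in\R\times\R^d:|\omega|\le1/T,\ |k|\le N\}$.

\begin{lem}\label{res}
Let $h$ be a twist with values in $\TT$, let $D=D(V)$ and $Q=Q(T,N)$. Let $\mathcal W\subset\R^{1+d}$ be a subspace orthogonal to $\Lambda^*\cap DQ$. Let $w\colon\R^{1+d}\to V$ be an $h$-equivariant exponential sum with frequencies in $Q$. Then there is a linear map $\eta\colon\mathcal W\to\ft$ such that
\[
w(z+v)=e^{\eta(v)}w(z),\qquad|\eta(v)|\le D\sup_{\xi\in Q}|\xi\cdot v|\qquad(v\in\mathcal W).
\]
\end{lem}

\begin{proof}
Suppose that the component of $w$ of weight $\mu$ contains the frequency $\xi$. By equivariance, $h(\l)$ acts on that weight space as $\ee(\xi\cdot\l)$. Two frequencies of the same component therefore differ by an element of $\Lambda^*\cap2Q$, and agree on $\mathcal W$.

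Choose a frequency $\xi_\mu$ for each non-zero component. If $\sum n_\mu\mu=0$ is an integer relation with $\sum|n_\mu|\le D$, then $\sum n_\mu\xi_\mu$ belongs to $\Lambda^*\cap DQ$ and vanishes on $\mathcal W$. So, for $v\in\mathcal W$, the numbers $\xi_\mu\cdot v$ satisfy all linear relations between these weights. By (W) we can solve $\mu(\eta(v))=\xi_\mu\cdot v$, linearly in $v$ and with the stated bound.
\end{proof}

We apply the lemma to two types of pairs $(T,N)$.

\emph{Type 0: $T=2D\Psi(DN)$.} Then $\Lambda^*\cap DQ=\{0\}$, and we take $\mathcal W=\R^{1+d}$.

\emph{Type 1: $d=1$, $T=3Dq$ and $N=(3D|q\a-p|)^{-1}$, with $p$ and $q\ge1$ coprime.} For $(\omega,k)\in\Lambda^*\cap DQ$, the integer $q\omega-k(q\a-p)$ has modulus at most $2/3$, so it vanishes. We take $\mathcal W=\R v$, where $v=(1,-\beta)$ and $\beta=\a-p/q$. Note that $|\beta|^{-1}=NT$.

In the rest of this section, $D=D(\fg\otimes\C)$.

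\subsection{Local conjugation}

\begin{lem}\label{step}
There are $\delta_0>0$ and $C_0\ge1$, depending only on $G,d,s$, with the following property. Let $(T,N)$ be of type 0 or 1, let $1\le M\le N$, and let $(h,F)$ be a system, $C^s$ in $x$, with $T|F|_M\le\delta_0$. Then there is a conjugation $B=P^{-1}e^Y$ from $h$ to some twist $h'$, with $Y$ $h$-equivariant, such that
\[
|B|_N\le C_0,\qquad|Y|_M\le C_0T|F|_M,\qquad|B*F|_N\le C_0(M/N)^s|F|_M.
\]
In type 0, $P(0,x)=e^{\eta(0,x)}$, where $\eta$ is linear with values in the Lie algebra of a torus, and $|\eta(0,x)|\le DN|x|$.
\end{lem}

\begin{proof}
\emph{Elimination of the fast modes.} Let $J$ be the convolution in $t$ with multiplier $\chi(T\omega)$, and let $j_T$ be its kernel. Let $I$ be the convolution with $1_{t>0}-\int_{-\infty}^tj_T$, whose $L^1$ norm is $\lesssim T$. Then $\partial_tI=1-J$. For an $h$-equivariant $Z$ put $Y=-IZ$, so that $\partial_tY=JZ-Z$. The equation $e^Y*F=JZ$ is then equivalent to
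\[
Z=e^{\ad Y}F+\sum_{j\ge1}\frac{(\ad Y)^j(JZ-Z)}{(j+1)!}.
\]
On the ball $|Z|_M\le2|F|_M$ we have $|Y|_M\lesssim T|F|_M\le\delta_0$. The right side equals $F$ at $Z=0$ and has Lipschitz constant $O(\delta_0)$ on this ball. It thus has a fixed point if $\delta_0$ is small.

The resonant part $F^\circ=S_NJZ$ is an equivariant exponential sum with frequencies in $Q(T,N)$. By \eqref{S1} and \eqref{S2},
\[
|F^\circ|_N\lesssim1/T,\qquad|JZ-F^\circ|_N\lesssim(M/N)^s|F|_M.
\]
It is now enough to find a twist $h'$ and a $G$-valued $P$ such that
\begin{equation}\label{P}
\partial_tP=F^\circ P,\qquad P(z+\l)=h(\l)P(z)h'(\l)^{-1},\qquad|P|_N\lesssim1,
\end{equation}
for then $B*F=\Ad(P^{-1})(JZ-F^\circ)$. Let $\TT$ be a maximal torus containing $h(\Lambda)$, and let $\eta$ be given by lemma \ref{res} for $w=F^\circ$.

\emph{Type 0.} Here $F^\circ(z)=\Ad(e^{\eta(z)})F^\circ(0)$. Put
\[
X=F^\circ(0)-\eta(1,0),\qquad P(t,x)=e^{\eta(t,x)}e^{tX}.
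\]
Then $\partial_tP=F^\circ P$, and $|P|_N\lesssim1$ because $|\eta(0,x)|\le DN|x|$. By equivariance, the elements $\nu(\l)=e^{-\eta(\l)}h(\l)$ of $\TT$ commute with $F^\circ(0)$, hence with $X$. So \eqref{P} holds with $h'(\l)=e^{-nX}\nu(\l)$ for $\l=(n,p-n\a)$. This is a twist by (G1).

\emph{Type 1.} Let $\zeta=\eta(v)$, so that $|\zeta|\le2D/T$. Solve $\partial_tP=F^\circ P$ on the line $x=0$ with $P(0)=1$, and extend $P$ to the plane by $P(z+\tau v)=e^{\tau\zeta}P(z)$. Since $F^\circ(z+\tau v)=\Ad(e^{\tau\zeta})F^\circ(z)$, we have everywhere
\[
\partial_tP=F^\circ P,\qquad(\partial_t-\beta\partial_x)P=\zeta P.
\]
Therefore $\partial_xP=\beta^{-1}(F^\circ-\zeta)P$, where $|\beta^{-1}(F^\circ-\zeta)|_N\lesssim N$. As $P$ is unitary, repeated differentiation gives $|P|_N\lesssim1$.

The map $h(\l)^{-1}P(\cdot+\l)$ solves the same two equations as $P$. This gives the middle relation of \eqref{P} with $h'(\l)=P(\l)^{-1}h(\l)$, and that relation shows that $h'$ is a homomorphism.

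To see that $h'$ is a twist, complete $\l_0=qv=(q,p-q\a)$ to a basis $(\l_0,\l_1)$ of $\Lambda$. The element $h'(\l_0)=e^{-q\zeta}h(\l_0)$ lies in $\TT$ and commutes with $\zeta$ and with all values of $F^\circ$. The identity component of its centralizer thus contains $\TT$ and all values of $P$, hence also $h'(\l_1)$. We conclude by (G1).
\end{proof}

Fix $\kappa$ with $C_0\kappa^s=\frac12$, and then $L\ge2C_0$ with $\kappa L^{1-r/s}\ge1$. We say that $(N,b)$ is \emph{attained} if there is a conjugation $B$ from $h_*$ to some twist such that
\[
|B|_N\le2C_0,\qquad|B*F_N|_N\le bN^{-r}.
\]

\begin{lem}\label{iter}
There is $C_1=C_1(G,d,r,s)$ with the following property. Suppose that $(N,b)$ is attained, that $(T,N')$ is of type 0 or 1 with $N'\ge LN$, and that
\begin{equation}\label{small}
T(b+C_1a)N^{-r}\le\delta_0.
\end{equation}
Then $\big(N',\frac12(b+C_1a)\big)$ is attained.
\end{lem}

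\begin{proof}
We work at the intermediate scale $M=\kappa N'(N/N')^{r/s}$. It lies in $[N,N']$ and satisfies $M^{-s}N'^{\,s-r}=\kappa^{-s}N^{-r}$. By \eqref{S3},
\[
F=B*F_{N'}=B*F_N+\Ad(B)(F_{N'}-F_N)
\]
satisfies $|F|_M\le(b+C_1a)N^{-r}$ for a suitable $C_1$. Lemma \ref{step} gives $B'$ with
\[
|(B'B)*F_{N'}|_{N'}\le C_0\kappa^s(N/N')^r|F|_M\le\tfrac12(b+C_1a)N'^{-r}.
\]
By \eqref{dilute}, $|B'B|_{N'}\le C_0(1+2C_0/L)\le2C_0$.
\end{proof}

\subsection{Cocycles of degree zero}

The next lemma is a form of the convergence of renormalization to commuting constants \cite{Kr01,Fr04,Ka16}.

\begin{lem}\label{entry}
Let $d=1$, $h_*=1$, and let $(\a,A)$ have degree zero. Suppose that any two commuting elements of $G$ lie in a torus. Then there is a sequence of attained pairs $(N,b)$ with $N\to\infty$ and $bN^{1-r}\to0$.
\end{lem}

\begin{proof}
Let $\Phi$ and $\Phi_N$ be the fundamental solutions of $F_*$ and $F_N$. We first work in a strip $|t|\le CN$, with $C$ arbitrary but fixed. There $\partial_x\Phi=o(N)$, since the degree is zero. As $r>1$, we have uniformly
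\[
F_N-F_*=o(1/N),\quad\partial_xF_N-\partial_xF_*=o(1),\quad\partial_x^jF_N=o(N^{j-1})\ \ (j\ge2).
\]
The first estimate gives $\Phi_N-\Phi=o(1)$. Comparing
\[
\partial_x\Phi_N=\Phi_N\int_0^t\Ad(\Phi_N^{-1})\,\partial_xF_N\,dt'
\]
with the same formula for $\Phi$, we get $\partial_x\Phi_N=o(N)$. Differentiating the formula, we get by induction
\begin{equation}\label{flat}
\partial_x^j\Phi_N=o(N^j)\qquad(1\le j\le s,\ |t|\le CN).
\end{equation}

Let $p_n/q_n$ be the convergents of $\a$, and take $N=q_n$. The vectors
\[
\l_1=(q_{n-1},p_{n-1}-q_{n-1}\a),\qquad\l_2=(q_n,p_n-q_n\a)
\]
form a basis of $\Lambda$. In the coordinates $(t/N,Nx)$, the matrix of this basis and its inverse have entries of modulus at most $1$.

For $\l=(t_\l,x_\l)\in\Lambda$, put $\Theta_\l(x)=\Phi_N(t_\l,x+x_\l)$. As $F_N$ is $\Lambda$-periodic,
\[
\Phi_N(z+\l)=\Phi_N(z)\Theta_\l(x),\qquad\Theta_{\l+\l'}(x)=\Theta_\l(x)\Theta_{\l'}(x+x_\l).
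\]
Pass to a subsequence along which $\Theta_{\l_i}(0)\to g_i$ for $i=1,2$. By \eqref{flat} and the last identity, $g_1$ and $g_2$ commute. So $h(\l_i)=g_i^{-1}$ defines a twist. For the same reason $\Theta_\l(x)h(\l)\to1$, uniformly for $|x|\lesssim1/N$ and for $\l$ with bounded coordinates in our basis.

Let $\rho$ be a fixed smooth compactly supported function of the coordinates in this basis, with $\sum_\l\rho(z+\l)=1$. Define
\[
\tilde P(z)=\sum_\l\rho(z+\l)\Phi_N(z+\l)h(\l)=\Phi_N(z)\sigma(z),
\]
where
\[
\sigma(z)=1+\sum_\l\rho(z+\l)\big(\Theta_\l(x)h(\l)-1\big).
\]
Then $\tilde P(z+\l)=\tilde P(z)h(\l)^{-1}$. On the fundamental parallelogram, \eqref{flat} gives $|\sigma-1|_N=o(1)$ and $|\partial_t\sigma|_N=o(1/N)$.

Let $\pr$ be the nearest point projection onto $G$ for the Hilbert--Schmidt norm. It is smooth near $G$ and commutes with left and right translations. Hence
\[
B=\pr(\tilde P)^{-1}=\pr(\sigma)^{-1}\Phi_N^{-1}
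\]
is a conjugation from $h_*$ to $h$, and $B*F_N=\pr(\sigma)^{-1}*0$. We obtain $|B|_N=1+o(1)$ and $|B*F_N|_N=o(1/N)$ on the parallelogram, and everywhere by equivariance.
\end{proof}

\subsection{The output of the scheme}

\begin{prop}\label{nf}
Suppose that $\Sigma_r(\a)<\infty$ and (L) holds, or that $A$ is homotopic to a constant and (G) holds. Then there are $N_n\to\infty$, $c_n\in G$ and $s$ times continuously differentiable $B_n\colon\T^d\to G$ such that, with $R_n=B_n(\cdot+\a)^{-1}c_nB_n$,
\begin{enumerate}
\item[(i)] $|B_n|_{N_n}\lesssim1$, and $\|\partial^j(A-R_n)\|_\infty\lesssim N_n^{j-r}$ for $0\le j<r$.
\end{enumerate}
If $\Sigma_r(\a)<\infty$, we can also arrange that $N_{n+1}=LN_n$ and
\begin{enumerate}
\item[(ii)] $|R_{n+1}-R_n|_{N_n}\lesssim N_n^{-r}$;
\item[(iii)] $B_{n+1}=E_ne^{Y_n}B_n$, where $(|Y_n|_{N_n})\in\ell^2$ and $E_n\colon\T^d\to G$ is a trigonometric polynomial with $O(1)$ terms and of degree $O(N_n)$.
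\end{enumerate}
\end{prop}

\begin{proof}
\emph{Iteration.} Under repeated use of lemma \ref{iter}, the parameter $b$ never exceeds $\max(b_0,C_1a)$, where $b_0$ is its initial value.

In case (L), $B=1$ attains $(1,b_0)$ with $b_0\lesssim a\lesssim\|f\|_{C^r}$. We use steps of type 0 with $N'=LN$. Since $\Psi(DLN)\le\Sigma_r(\a)^{1/2}(DLN)^r$, condition \eqref{small} holds at every step if $\varepsilon_0$ is small.

In case (G), we lift $A$ to the cover of (G2). The lift has degree zero and is homotopic to a constant, and by (G3) the conclusions descend to $G$. We start from a pair given by lemma \ref{entry}. At scale $N$, let $(p,q)$ minimize $|q\a-p|$ subject to $1\le q\le DLN$. Then $p$ and $q$ are coprime, and $|q\a-p|^{-1}=\Psi(DLN)$.
\begin{itemize}
\item If $\Psi(DLN)\le3DLN$, we make a step of type 0 with $N'=LN$.
\item Otherwise, we make the step of type 1 given by $(p,q)$. It has $N'>LN$.
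\end{itemize}
In both cases $T\le6D^2LN$. So \eqref{small} follows from $6D^2L(b+C_1a)N^{1-r}\le\delta_0$. This holds at every step if we start far enough in the sequence of lemma \ref{entry}. If moreover $\Sigma_r(\a)<\infty$, then $\Psi(DLN)N^{-r}\to0$ by lemma \ref{arith}. As $b$ is bounded, from some step on we can use only type 0 with $N'=LN$. We do so, and renumber from that step.

\emph{Return to discrete time.} Let $\tilde B_n$ be the conjugation at scale $N_n$, from $h_*$ to $h_n$. Let $\ft_n$ be the Lie algebra of a maximal torus containing $h_n(\Lambda)$. Choose linear maps $\sigma_n\colon\R^d\to\ft_n$, of bounded norm, with $e^{\sigma_n(p)}=h_n(0,p)$ for $p\in\Z^d$. Put
\[
B_n(x)=e^{-\sigma_n(x)}\tilde B_n(0,x),\qquad c_n=e^{-\sigma_n(\a)}h_n(1,-\a)^{-1}.
\]
Then $B_n$ is $\Z^d$-periodic and $|B_n|_{N_n}\lesssim1$.

Let $A^{[N]}$ be the return map of $(h_*,F_N)$. We apply Gronwall's inequality on $0\le t\le1$ to the system $\tilde B_n*F_{N_n}$, and then, using \eqref{S3}, to the pair $F_N,F_{LN}$. This gives
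\[
|A^{[N_n]}-R_n|_{N_n}\lesssim N_n^{-r},\qquad|A^{[LN]}-A^{[N]}|_N\lesssim N^{-r}.
\]
Since $A^{[N]}\to A$ uniformly, (i) and (ii) follow.

For (iii), let $Y$ and $\eta$ be those of lemma \ref{step} at the $n$-th step, and take
\[
Y_n=\Ad(e^{-\sigma_n})Y(0,\cdot),\qquad E_n=e^{-\sigma_{n+1}}e^{-\eta(0,\cdot)}e^{\sigma_n}.
\]
The map $Y_n$ is periodic, and $|Y_n|_{N_n}\lesssim\Psi(DLN_n)N_n^{-r}$, which is in $\ell^2$ by lemma \ref{arith}. The map $E_n=B_{n+1}B_n^{-1}e^{-Y_n}$ is then periodic too. It is a sum of at most $m^3$ exponentials, of frequencies $O(N_n)$.
\end{proof}

The homotopy assumption can be removed by passing to a cover of the base.

\begin{lem}\label{cover}
If (G) holds, then for some $l\ge1$ the map $A(l\,\cdot)$ is homotopic to a constant. The cocycle $(\a/l,A(l\,\cdot))$ has degree zero and has $(\a,A)$ as a factor, and $\Sigma_r(\a/l)\le l^2\Sigma_r(\a)$.
\end{lem}

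\begin{proof}
Compose $A_n$ with a character of $G$. The resulting winding number is linear in $n$ and is $o(n)$, so it vanishes. As $\pi_1([G,G])$ is finite, the class of $A$ has finite order $l$. The factor map is $(x,y)\mapsto(lx,y)$, and $\|k\a\|_\Z\le l\|k\a/l\|_\Z$.
\end{proof}

\begin{prop}\label{rigid}
The cocycles of theorems \ref{general} and \ref{ar} are rigid.
\end{prop}

\begin{proof}
By lemma \ref{cover} we may assume that (i) holds. In all cases $r>d$. Given an integer $J$, the pigeonhole principle provides $1\le l\lesssim(JN_n)^dJ^m$ such that $\operatorname{dist}(l\a,\Z^d)\lesssim(JN_n)^{-1}$ and $|c_n^l-1|\lesssim1/J$. Then
\[
A_l=B_n(\cdot+l\a)^{-1}c_n^lB_n+O(lN_n^{-r})=1+O\big(J^{-1}+J^{d+m}N_n^{d-r}\big).
\]
Let $n\to\infty$, and let $J\to\infty$ slowly. The times $l$ tend to infinity because $\a$ is minimal.
\end{proof}

\begin{proof}[Proof of theorem \ref{ar}]
Rigidity has just been proved. The estimates follow from (i) and the Leibniz rule, after approximating each $B_n$ closely enough by a smooth map. For a $C^\infty$ cocycle they hold for every $r$, which gives almost reducibility. Conversely, the degree and the homotopy class are invariant under smooth conjugation, and the degree is at most $\|\partial A\|_\infty$.
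\end{proof}

\section{Proof of the spectral decomposition}

Theorem \ref{general} will follow from the next statement, in which $H$ need not be the Mackey group.

\begin{prop}\label{key}
Let $\Sigma_r(\a)<\infty$ and let $A$ satisfy (i)--(iii) of proposition \ref{nf}. Suppose that $g\colon\T^d\to G$ is measurable and that $g(\cdot+\a)^{-1}Ag$ takes values in a closed subgroup $H$. Let $K=[H^0,H^0]$. Then the induced cocycle on $\T^d\times H/K$ has pure point spectrum. If $H$ is abelian, $(\a,A)$ is measurably reducible.
\end{prop}

By (G3), $H$ is the stabilizer of a vector $v_*$ in a representation $V$. Let $\OO=Gv_*$. The bounded function $u=gv_*\colon\T^d\to\OO$ satisfies
\[
u(x+\a)=A(x)u(x).
\]
Again by (G3), properties (i)--(iii) persist when the maps are viewed as operators on $V$. We abbreviate $|\cdot|_{N_n}$ to $|\cdot|_n$. The norms $|\cdot|_n$ and $|\cdot|_{n+1}$ are uniformly equivalent.

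\subsection{Approximation of the invariant section}

\begin{lem}\label{approx}
There are $v_n\in V$ and linear maps $\eta_n$, from $\R^{1+d}$ to the Lie algebra of a maximal torus containing $c_n$, such that the functions $w_n(x)=B_n(x)^{-1}e^{\eta_n(0,x)}v_n$ have the following properties.
\begin{enumerate}
\item[(a)] The elements $c_ne^{\eta_n(1,-\a)}$ and $e^{\eta_n(0,p)}$, $p\in\Z^d$, fix $v_n$. Also, $\eta_n(1,0)\to0$.
\item[(b)] $(\|w_n-\Pi_{N_n}u\|_{L^2})\in\ell^2$.
\item[(c)] $|w_n|_n\lesssim1$ and $|w_n(\cdot+\a)-R_nw_n|_n\lesssim N_n^{-r}$.
\item[(d)] The numbers $\theta_n=|w_{n+1}-w_n|_n$ are square summable.
\end{enumerate}
\end{lem}

\begin{proof}
By (iii),
\[
B_n=E_{n-1}\cdots E_0B_0+\sum_{j<n}E_{n-1}\cdots E_j\,(e^{Y_j}-1)B_j.
\]
Replace $B_0$ and each $(e^{Y_j}-1)B_j$ by its image under $S_{N_n}$. We get a trigonometric polynomial of degree at most $C_2N_n$, for some $C_2$. By \eqref{S1}, its uniform distance to $B_n$ is
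\[
\lesssim\epsilon_n:=L^{-n}+\sum_{j<n}L^{j-n}|Y_j|_j,
\]
and $(\epsilon_n)\in\ell^2$. Put $N_n'=(C_2+1)N_n$ and $\mathcal P_n=B_n^{-1}\Pi_{N_n'}B_n$. It follows that, in operator norm on $L^2$,
\[
\mathcal P_n\Pi_{N_n}=\Pi_{N_n}+O(\epsilon_n),\qquad\mathcal P_n(1-\Pi_{2N_n'})=O(\epsilon_n).
\]
The annuli $N_n<|k|\le2N_n'$ have bounded overlap, so
\begin{equation}\label{square}
(\|\mathcal P_nu-\Pi_{N_n}u\|_{L^2})\in\ell^2.
\end{equation}

Let $\tilde f_n=\Pi_{N_n'}(B_nu)$. By (i) and the invariance of $u$,
\begin{equation}\label{almostinv}
\|\tilde f_n(\cdot+\a)-c_n\tilde f_n\|_{L^2}\lesssim N_n^{-r}.
\end{equation}
Expand $\tilde f_n$ in the orthogonal terms $\ee(k\cdot x)f_{\mu,k}$, where $f_{\mu,k}$ has weight $\mu$ for a maximal torus containing $c_n$. Attach to each term the number $\omega\in(-\frac12,\frac12]$ such that $c_n$ acts on it as $\ee(k\cdot\a-\omega)$. The operator in \eqref{almostinv} multiplies the term by a scalar of modulus at least $4|\omega|$.

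Let $D=D(V)$ and $T_n=2D\Psi(DN_n')$, and let $f_n$ be the sum of the terms with $|\omega|\le1/T_n$. Then $f_n$ also satisfies \eqref{almostinv}, and $\|\tilde f_n-f_n\|_{L^2}\lesssim T_nN_n^{-r}$, which is in $\ell^2$ by lemma \ref{arith}. With \eqref{square}, this proves (b) for $w_n=B_n^{-1}f_n$.

The sum of the $\ee(\omega t+k\cdot x)f_{\mu,k}$ over the retained terms is equivariant for the twist $(l,p-l\a)\mapsto c_n^{-l}$, and the pair $(T_n,N_n')$ is of type 0. By lemma \ref{res} this sum equals $e^{\eta_n(t,x)}v_n$, with $|\eta_n(1,0)|\le D/T_n\to0$. Equivariance now gives (a).

In particular $f_n$ has at most $\dim V$ frequencies. For trigonometric polynomials with $O(1)$ terms and of degree $O(N_n)$, we have $|\cdot|_n\lesssim\|\cdot\|_{L^2}$. Applied to $f_n$ and to $f_n(\cdot+\a)-c_nf_n$, this gives (c). Finally,
\[
B_{n+1}(w_{n+1}-w_n)=(f_{n+1}-E_nf_n)-E_n(e^{Y_n}-1)f_n.
\]
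The left side is square summable in the $L^2$ norm by (b), and the last term is square summable in $|\cdot|_n$ by (iii). So $f_{n+1}-E_nf_n$ is square summable in $L^2$. It has $O(1)$ terms and degree $O(N_n)$, so it is square summable in $|\cdot|_n$ as well. This proves (d).
\end{proof}

\subsection{Transport of frames}

The distance from $w_n(x)$ to $\OO$ equals that from $v_n$ to $\OO$, so it does not depend on $x$. It tends to $0$, since $w_n\to u$ in $L^2$. Let $\pr$ now denote the nearest point projection onto $\OO$, which is smooth and $G$-equivariant near $\OO$. For large $n$ put $u_n=\pr(w_n)$. Then $u_n\to u$ in $L^2$, and the estimates (c) and (d) hold for $u_n$ too.

For nearby points $y,y'\in\OO$, let $\Gamma(y',y)=e^X$, where $X\in\fg$ is the unique small vector, orthogonal to the stabilizer algebra of $y$, with $e^Xy=y'$. By the inverse function theorem $\Gamma$ is well defined and smooth near the diagonal, and
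\begin{equation}\label{equiv}
\Gamma(y,y)=1,\qquad\Gamma(cy',cy)=c\,\Gamma(y',y)\,c^{-1}\quad(c\in G).
\end{equation}
Fix a large $n_0$, and define
\[
\Gamma_n=\Gamma(u_{n+1},u_n),\qquad W_{n_0}=1,\qquad W_{n+1}=\Gamma_nW_n.
\]
Thus $W_nu_{n_0}=u_n$.

\begin{lem}\label{conv}
We have $|W_n|_n\lesssim1$, and $W_n$ converges in $L^2$ to a map $W\colon\T^d\to G$.
\end{lem}

\begin{proof}
Let $y_n=|W_n|_n-1$. Since $|\Gamma_n-1|_n\lesssim\theta_n$, \eqref{dilute} gives
\[
1+y_{n+1}\le(1+C\theta_n)(1+y_n/L).
\]
As $L\ge2$ and $(\theta_n)\in\ell^2$, we get $(y_n)\in\ell^2$. Likewise, $N_n^{-1}\|\partial w_n\|_\infty\lesssim L^{-n}+\sum_{j<n}L^{j-n}\theta_j$ is in $\ell^2$.

By Taylor's formula we have, uniformly in $x$,
\[
W_{n+1}-W_n=M_n(w_{n+1}-w_n)+O(\theta_n^2),
\]
where the $\R$-linear map $M_n(x)$ is a fixed smooth function of $(w_n(x),W_n(x))$. Therefore
\[
\|M_n\|_\infty\lesssim1,\qquad\|M_{n+1}-M_n\|_\infty\lesssim\theta_n,\qquad(N_n^{-1}\|\partial M_n\|_\infty)\in\ell^2.
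\]
Write $w_n=\Pi_{N_n}u+\rho_n$, $\Delta_n=(\Pi_{N_{n+1}}-\Pi_{N_n})u$ and $M_n'=S_{N_n/2}M_n$. Both $\|\rho_n\|_{L^2}$ and $\|\Delta_n\|_{L^2}$ are square summable. We use the paraproduct type decomposition
\[
M_n(w_{n+1}-w_n)=M_n(\rho_{n+1}-\rho_n)+(M_n-M_n')\Delta_n+M_n'\Delta_n.
\]
The series of the first terms converges in $L^2$, by summation by parts and the Cauchy--Schwarz inequality. That of the second terms converges absolutely, by \eqref{S1} and Cauchy--Schwarz. The third terms have square summable norms, and their frequencies lie in the annuli $N_n/2\le|k|\le2N_{n+1}$, which have bounded overlap. So their series converges too.
\end{proof}

\subsection{The cocycle in the limit frame}

\begin{proof}[Proof of proposition \ref{key}]
\emph{The approximate cocycles.} The map
\[
\hat R_n=\Gamma\big(u_n(\cdot+\a),R_nu_n\big)\,R_n
\]
sends $u_n$ to $u_n(\cdot+\a)$. Write $\approx$ for equality up to $O(N_n^{-r})$ in the norm $|\cdot|_n$. By (ii), (c) and \eqref{equiv},
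\[
\hat R_n\approx R_n\approx\hat R_{n+1},\qquad\Gamma_n(\cdot+\a)\approx\Gamma(R_nu_{n+1},R_nu_n)=R_n\Gamma_nR_n^{-1}.
\]
Consequently,
\begin{equation}\label{hol}
Z_n:=\hat R_n^{-1}\,\Gamma_n(\cdot+\a)^{-1}\hat R_{n+1}\Gamma_n\approx1.
\end{equation}
The point is that the error is of size $N_n^{-r}$, even though $\Gamma_n-1$ is only $O(\theta_n)$.

Write $\eta=\eta_{n_0}$, and choose $g_0\in G$ with $g_0v_*=\pr(v_{n_0})$. By (a), the elements
\[
\gamma(p)=g_0^{-1}e^{\eta(0,p)}g_0\quad(p\in\Z^d),\qquad c_*=g_0^{-1}c_{n_0}e^{\eta(1,-\a)}g_0
\]
belong to $H$. They also lie in a common torus of $G$. Define frames on $\R^d$ by
\[
\Omega_n(x)=W_n(x)B_{n_0}(x)^{-1}e^{\eta(0,x)}g_0.
\]
Then $\Omega_nv_*=u_n$, $\Omega_n(x+p)=\Omega_n(x)\gamma(p)$ and $|\Omega_n|_n\lesssim1$. The maps
\[
a_n=\Omega_n(\cdot+\a)^{-1}\hat R_n\Omega_n
\]
take values in $H$ and satisfy
\[
a_n(x+p)=\gamma(p)^{-1}a_n(x)\gamma(p),\qquad a_{n+1}=a_n\,\Omega_n^{-1}Z_n\Omega_n.
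\]
Moreover, $a_{n_0}=c_*\,g_0^{-1}e^{-\eta(1,0)}g_0+O(N_{n_0}^{-r})$ uniformly. So, if $n_0$ is large, (a) and \eqref{hol} allow us to take logarithms in $H$:
\[
a_{n_0}=c_*e^{X},\qquad a_{n+1}=a_ne^{X_n},\qquad|X|_{n_0}<\infty,\quad|X_n|_n\lesssim N_n^{-r}.
\]

\emph{Passage to the limit.} By lemma \ref{conv}, $\Omega_n$ converges locally in $L^2$ to a frame $\Omega$ with $\Omega v_*=u$. As $\hat R_n\to A$ uniformly, $a_n$ converges to $a_\infty=\Omega(\cdot+\a)^{-1}A\Omega$.

Let bars denote images in $\bar H=H/K$ and in its Lie algebra $\fz$. The identity component of $\bar H$ is a torus, so
\[
\bar a_\infty=\bar c_*e^{\varphi},\qquad\varphi=\bar X+\sum_{n\ge n_0}\bar X_n,\qquad\varphi(x+p)=\Ad(\bar\gamma(p))^{-1}\varphi(x).
\]
The group $H$ acts on $\fz$ through the finite group $H/H^0$, of order $q$ say. Hence $\varphi$ and all its summands are $q\Z^d$-periodic. Expand them in the characters $\ee(k\cdot x/q)$, $k\in\Z^d$. The bound on $X_n$ gives
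\begin{equation}\label{decay}
\Big(\sum_{|k|\ge N_j}|\hat\varphi(k)|^2\Big)^{1/2}\lesssim N_j^{-s}+\sum_{n<j}N_n^{s-r}N_j^{-s}+\sum_{n\ge j}N_n^{-r}\lesssim N_j^{-r}.
\end{equation}

\emph{The cohomological equation.} Let $\varphi_0$ be the mean of $\varphi$, which is fixed by every $\Ad(\bar\gamma(p))$. Consider the equation
\[
\Ad(\bar c_*)^{-1}\psi(x+\a)-\psi(x)=\varphi(x)-\varphi_0.
\]
The eigenvalues $\zeta$ of $\Ad(\bar c_*)^{-1}$ satisfy $\zeta^q=1$, so the divisors obey
\[
|\zeta\,\ee(k\cdot\a/q)-1|\ge q^{-1}|\ee(k\cdot\a)-1|\ge4q^{-1}\|k\cdot\a\|_\Z.
\]
By lemma \ref{arith}, $\sum_j\Psi(N_{j+1})^2N_j^{-2r}<\infty$. Together with \eqref{decay}, this shows that there is a unique solution $\psi\in L^2(\R^d/q\Z^d,\fz)$ of mean zero. By uniqueness, $\psi(x+p)=\Ad(\bar\gamma(p))^{-1}\psi(x)$.

The set $\{(x,y):yv_*=u(x)\}\subset\T^d\times G$ is invariant under $(\a,A)$, and its quotient by the right action of $K$ is the system we want to study. Use the frame $\Omega$ on it, followed by the change of variable $e^{\psi}$. The system becomes the map
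\[
(x,y)\mapsto(x+\a,\bar c_*e^{\varphi_0}y)
\]
on the quotient of $\R^d\times\bar H$ by the relations $(x,y)\sim(x+p,\bar\gamma(p)^{-1}y)$. This is an isometry of a compact Riemannian manifold. Its powers are dense in a compact abelian group of isometries, so its spectrum is pure point.

Suppose finally that $H$ is abelian, so that $\bar H=H$. By (G1), $\gamma(\Z^d)$, $c_*$ and $e^{\varphi_0}$ lie in one torus of $G$. Let $\sigma$ be a linear map from $\R^d$ to its Lie algebra with $e^{\sigma(p)}=\gamma(p)$. Then $\Omega e^{\psi}e^{-\sigma}$ is $\Z^d$-periodic, and in this frame the cocycle is the constant $e^{\sigma(\a)}c_*e^{\varphi_0}$.
\end{proof}

\begin{proof}[Proof of theorem \ref{general}]
Let $H$ be the Mackey group and $\tilde A=g(\cdot+\a)^{-1}Ag$. By propositions \ref{nf} and \ref{key}, the cocycle induced on $\T^d\times H/K$ has pure point spectrum. If $A$ is not homotopic to a constant, we apply them on the cover of lemma \ref{cover}, and use that pure point spectrum passes to factors.

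Use the coordinates $(x,g(x)^{-1}y)$, and decompose $L^2(G)$ under left translations by $H$. Then $U$ is a direct sum of operators
\[
U_\pi f(x)=\pi(\tilde A(x))^{-1}f(x+\a),\qquad f\in L^2(\T^d,V_\pi),
\]
where the $\pi$ are irreducible representations of $H$.

Suppose that $U_\pi$ has an eigenvector $f$. The function $\pi(y)^{-1}f(x)f(x)^*\pi(y)$ on $\T^d\times H$ is invariant, hence constant by ergodicity. This constant commutes with $\pi(H)$ and has rank one, so $\dim\pi=1$ by Schur's lemma. In particular, $\pi$ is trivial on $K$.

Conversely, let $\pi$ be any irreducible representation of $H$ trivial on $K$. Then $U_\pi$ occurs in the Koopman operator of $\T^d\times H/K$, so it has pure point spectrum, and $\dim\pi=1$ by the above. This proves item 1.

Item 2 follows from item 1 and proposition \ref{rigid}. If $K$ is trivial, then $H$ is abelian by item 1, and proposition \ref{key} gives reducibility. Conversely, a reducible cocycle has pure point spectrum, so $K$ is trivial by item 1.
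\end{proof}

\section{Optimality and proof of the dichotomy}

In this section $G=SU(2)$. The first lemma is a classical kind of construction with lacunary series, in the spirit of \cite{MS}.

\begin{lem}\label{counter}
If $\Sigma_r(\a)=\infty$, there are a real $\phi\in C^r(\T^d)$ and arbitrarily small $t$ such that $\operatorname{diag}(e^{it\phi},e^{-it\phi})$ is neither ergodic nor measurably reducible. If $\a$ is not Diophantine, $\phi$ can be taken in $C^\infty$.
\end{lem}

\begin{proof}
By lemma \ref{arith}, keeping one dyadic shell out of three, we find $k_j$ with $|k_{j+1}|\ge4|k_j|$ such that the numbers $b_j=|k_j|^{-r}$ satisfy
\begin{equation}\label{div}
\sum_jb_j^2\,\|k_j\cdot\a\|_\Z^{-2}=\infty.
\end{equation}
The function $\phi=\sum b_j\cos(2\pi k_j\cdot x)$ is $C^r$. If $\a$ is not Diophantine, we take instead $\|k_j\cdot\a\|_\Z\le b_j=|k_j|^{-j}$, and $\phi$ is $C^\infty$. The Birkhoff sums $\phi_n$ have mean zero and satisfy
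\[
\|\phi_n\|_{L^2}^2=\frac12\sum_jb_j^2\,\frac{\sin^2(\pi nk_j\cdot\a)}{\sin^2(\pi k_j\cdot\a)},\qquad\|\phi_n\|_{L^4}\lesssim\|\phi_n\|_{L^2},
\]
the inequality being due to lacunarity. Averaging over $n$ and using \eqref{div}, we see that $\|\phi_n\|_{L^2}$ is unbounded.

A diagonal cocycle is never ergodic. If ours is measurably reducible, it has an eigenvector in $L^2(\T^d,\C^2)$. Taking a non-zero coordinate, we get $e^{it\phi}=\zeta f(\cdot+\a)/f$, with $\zeta$ constant and $|f|=1$. The $t$ for which such a relation holds form a subgroup of $\R$. It suffices to show that this subgroup is proper, since it then contains no interval.

Suppose that it equals $\R$. If $n\a\to0$ in $\T^d$, then $e^{it(\phi_n(x)-\phi_n(x'))}\to1$ in $L^2(\T^{2d})$ for every $t$. By L\'evy's continuity theorem, $\phi_n(x)-\phi_n(x')\to0$ in measure. The $L^4$ bound and the Paley--Zygmund inequality then give $\|\phi_n\|_{L^2}\to0$. So $\|\phi_n\|_{L^2}\le1$ whenever $n\a$ lies in some neighborhood of $0$. These $n$ have bounded gaps, so $\|\phi_n\|_{L^2}$ is bounded, a contradiction.
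\end{proof}

The second lemma is essentially due to Fr\k{a}czek \cite{Fr00}. We include the short proof.

\begin{lem}\label{nonzero}
A $C^1$ cocycle of non-zero degree in $\T\times SU(2)$ is neither ergodic nor measurably reducible.
\end{lem}

\begin{proof}
The maps $b_n=\frac1nA_n^{-1}\partial A_n$ are the ergodic averages of $b_1$ for the unitary operator $b\mapsto\Ad(A^{-1})b(\cdot+\a)$. They converge in $L^2$ to a fixed vector $b_\infty$. By unique ergodicity of the rotation by $n\a$, the degree is at most $\|b_n\|_{L^1}$ for each $n$. So $b_\infty\ne0$, and $\Ad(y^{-1})b_\infty(x)$ is a non-constant invariant function.

For smooth $f_1,f_2\colon\T\to\C^2$, integration by parts gives
\[
\int\langle A_nb_nf_1,f_2(\cdot+n\a)\rangle=O(1/n).
\]
Hence $\int\langle A_nb_\infty f_1,f_2(\cdot+n\a)\rangle\to0$. The norm $|b_\infty|$ is a non-zero constant and $b_\infty^2=-|b_\infty|^2$, so the functions $b_\infty f_1$ are dense in $L^2(\T,\C^2)$. The cocycle is therefore mixing on this space. It has no eigenvector there, and cannot be reducible.
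\end{proof}

\begin{proof}[Proof of theorem \ref{main} and corollary \ref{cor}]
Assume (a), and let $A$ satisfy (L) or (G). In both cases $A$ is homotopic to a constant, and we apply theorem \ref{general}.

If $H\ne SU(2)$, then $H^0$ is abelian. So $K$ is trivial and the cocycle is measurably reducible. If $H=SU(2)$, then $K=SU(2)$, and the spectrum is purely singular continuous in the orthogonal complement of $L^2(\T^d)$. The cocycle is rigid, and it is uniquely ergodic because it is an ergodic compact group extension of a uniquely ergodic system \cite{Fu}.

This proves (b), and together with lemma \ref{nonzero} it proves (c). If (a) fails, lemma \ref{counter} contradicts (b). It contradicts (c) as well, since $\partial\phi$ has mean zero and the cocycles of that lemma therefore have degree zero. The corollary follows from lemma \ref{arith} and the $C^\infty$ case of lemma \ref{counter}.
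\end{proof}

\end{document}
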